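\documentclass[reqno]{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}{Proposition}
\theoremstyle{definition}
\newtheorem{defn}{Definition}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\Lat}{\mathbb L}
\newcommand{\T}{\mathcal T}
\newcommand{\V}{\mathcal V}
\newcommand{\F}{\mathbf F}
\newcommand{\e}{\mathrm e}
\newcommand{\im}{\mathrm i}
\newcommand{\di}{\mathrm d}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Real}{Re}
\DeclareMathOperator{\Imag}{Im}

\begin{document}

\title[Field induced localization and the Kubo formula]{Field induced
localization and the breakdown of the Kubo formula for lattice Hamiltonians
of Landau type}
\author{Claude}
\date{Autonomous unpublished manuscript}

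\begin{abstract}
We study the current driven by a uniform electric field of strength $F$,
switched on over a time $\tau$, in two dimensional lattice models with an
i.i.d.\ potential. We prove that an arbitrarily weak field localizes all
states, at any disorder strength, with localization length at most
$\e^{C/F}$. Consequently the time averaged Hall current disappears when
$F\log\tau$ is large. For a Fermi level in a spectral gap, the
Kubo-\v{S}treda formula holds when $F\log\tau$ is small. Thus, if the Chern
number is not zero, the adiabatic and weak field limits do not commute, and
the scale $\log\tau\asymp1/F$ is sharp. The proof rests on an optimal
exponential bound for the localization length of a general disordered strip,
obtained from a martingale argument and analytic continuation in the potential.
\end{abstract}

\maketitle

\section{Introduction}

We determine for how long the Kubo formula describes the Hall current of a
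disordered lattice electron gas in a uniform electric field, and what happens
afterwards. The theory of the integer quantum Hall effect \cite{TKNN,BES,AG}
starts from this formula, and its derivation from the Schr\"odinger equation
is an old problem \cite[Problem 4B]{Si}. Elgart and Schlein \cite{ES} derived
it for a Landau Hamiltonian with a spectral gap, driven by a small potential
step. Here the driving potential is linear. This is the perturbation that
defines the conductivity, and however weak it is, it does not preserve the gap.

Our basic example is the disordered lattice Landau Hamiltonian on
$\ell^2(\Z^2)$,
\begin{equation}\label{eq:harper}
(H\psi)(x)\ =\ \sum_{|y-x|=1}\e^{\im B(x_1y_2-x_2y_1)/2}\,\psi(y)
\ +\ \omega_x\psi(x)\,,
\end{equation}
with bounded i.i.d.\ random variables $\omega_x$, which may be arbitrarily
small. Any periodic or magnetic hopping of finite range will do as well. The
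field $\F\in\R^2$, of strength $F=|\F|$, enters through
\begin{equation}\label{eq:Ht}
H(t)\ =\ H\ -\ g(t/\tau)\,\F\cdot x\,,\qquad 0\le t\le\tau\,,
\end{equation}
where $g\in C^2([0,1];[0,1])$, $g(0)=0$, and $g=1$ on $[\frac12,1]$. The
system starts in the Fermi projection $P=\chi(H<E_F)$. We write $\mathbf j(t)$
for the current density and
\begin{equation}\label{eq:J}
\mathbf J\ =\ \frac2\tau\int_{\tau/2}^{\tau}\mathbf j(t)\,\di t
\end{equation}
for its average after the field has been switched on. Linear response theory
predicts $\mathbf J\approx\sigma\F$, where
\begin{equation}\label{eq:kubo}
\sigma_{jk}\ =\ \im\,\T\bigl(P\,[\,[P,x_j],[P,x_k]\,]\bigr)
\end{equation}
is the Kubo-\v{S}treda conductivity and $\T$ is the trace per unit area.

This prediction is obtained by letting $F\to0$ at fixed $\tau$. In an
experiment the field is fixed and the time is long, and van Kampen \cite{VK}
objected that the calculation has no evident bearing on that situation. We show
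that the outcome does depend on the order of the limits, and we locate the
boundary between the two regimes. If $E_F$ lies in a spectral gap, there are
constants $0<c<C$ such that, as $F\to0$ and $\tau\to\infty$,
\begin{equation}\label{eq:summary}
\mathbf J\ =\
\begin{cases}
\sigma\F+o(F)&\text{if }F\log\tau\le c\,,\\
o(F)&\text{if }F\log\tau\ge C\,.
\end{cases}
\end{equation}
The second line is the main assertion, and it needs no gap. It follows from a
localization theorem: for every $\F\ne0$ the operator $H-\F\cdot x$ is
dynamically localized at all energies, with localization length at most
$\e^{C/F}$. In particular, the delocalized states which a nonzero Chern number
forces on $H$ do not survive in any field.

The key step is a bound $\e^{CW}$ on the localization length of a strip of
width $W$, with a constant that does not depend on the background potential.
The ideas behind it are described in Section \ref{sec:kubo}.

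Earlier derivations of the Kubo formula fall into two groups. For bounded
potential drops, gapped systems are treated in \cite{ASY,ES,BDF}. De Roeck,
Elgart and Fraas \cite{DEF} treat a mobility gap along a particular joint
limit. They formulate the order of limits problem that we study, and single out
the uniform field as a case left open. For a uniform field, the weak field limit
is taken first in \cite{BES,AG,BGKS}. In gapped systems, the almost stationary
states of Nenciu and Teufel \cite{N91,T} justify the formula for times up to any
power of $1/F$; see also \cite{MM}. Henheik and Teufel \cite{HT} point out that
tunnelling should prevent one from letting $\tau\to\infty$ first. We know of no
earlier proof that the quantized current decays, and of no upper bound on its
lifetime. That a field turns a planar lattice into an effectively one
dimensional system was used heuristically and numerically by Kolovsky \cite{Ko}.

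Localization in a fixed strip is classical \cite{GM,KLS}, but those proofs do
not control the dependence on $W$. For the Anderson model, Bourgain \cite{Bo}
bounded the localization length by $\exp(CW\log^4W)$. Binder, Goldstein and
Voda \cite{BGV} obtained $\exp(CW^2)$ for more general transverse hopping, under
a condition on the tails of the potential. Polynomial bounds are known when the
randomness is matrix valued \cite{Sch,Dr}; see also \cite{Y}. These results do
not cover our operators, for which the exponential bound is optimal.

Section \ref{sec:main} contains the precise statement. In Section
\ref{sec:kubo} we state three propositions and deduce the theorem from them.
The proposition on strips is proved in Section \ref{sec:strip}, and the other
two in Section \ref{sec:field}.

\section{Statement of the main result}\label{sec:main}

Let $\Lat\subset\R^2$ be a $\Z^2$-periodic set with $q<\infty$ points in the
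cell $[0,1)^2$. We write $Q(x,y)=\langle\delta_x,Q\delta_y\rangle$ for the
kernel of an operator on $\ell^2(\Lat)$.

\begin{defn}\label{def:H}
A \emph{lattice Hamiltonian of Landau type} is an operator $H=H_0+V_\omega$ on
$\ell^2(\Lat)$ with the following properties.
\begin{itemize}
\item[a)] $H_0$ is bounded and self-adjoint, and $H_0(x,y)=0$ for $|x-y|>R$,
where $R\ge1$. It commutes with magnetic translations
$(M_a\psi)(x)=\e^{\im\vartheta_a(x)}\psi(x-a)$, $a\in\Z^2$, for some real
functions $\vartheta_a$.
\item[b)] $V_\omega$ is multiplication by i.i.d.\ random variables $\omega_x$.
Their density $\rho$ is bounded, has compact support, and satisfies
$\rho\ge\rho_->0$ on some interval $[a_0-\delta,a_0+\delta]$, $\delta>0$.
\end{itemize}
\end{defn}

A random operator $Q_\omega$ is \emph{covariant} if
$M_aQ_\omega M_a^*=Q_{\omega(\cdot-a)}$. On uniformly bounded covariant
operators,
$$\T(Q)\ =\ \E\sum_{x\in\Lat\cap[0,1)^2}Q_\omega(x,x)$$
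is a positive cyclic functional with $\T(1)=q$.

The propagator of \eqref{eq:Ht} is $U(t)=\e^{\im\mathbf a(t)\cdot x}\widehat U(t)$,
where $\mathbf a(t)=\F\int_0^tg(s/\tau)\,\di s$ and $\widehat U$ is generated by
the bounded covariant operators
$\e^{-\im\mathbf a(t)\cdot x}H\e^{\im\mathbf a(t)\cdot x}$. Conjugation by
$U(t)$ therefore preserves covariance and $\T$. The same holds for the group
generated by
$$H^{\F}\ =\ H-\F\cdot x\,.$$
The state, the velocity and the current density are
$$\varrho(t)=U(t)PU(t)^*\,,\qquad \mathbf v=\im[H,x]\,,\qquad
\mathbf j(t)=\T\bigl(\varrho(t)\mathbf v\bigr)\,.$$

The first two parts of the theorem hold without any spectral assumption. The
third part shows that their exponential scale is the right one.

\begin{thm}\label{thm}
Let $H$ be a lattice Hamiltonian of Landau type. There are positive constants
$C$, $C_+$, $c_-$ such that the following holds for $0<F\le1$, for every
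direction of $\F$, and for $\tau\ge1$.
\begin{enumerate}
\item{}[Localization] For all $x,y\in\Lat$,
\begin{equation}\label{eq:loc}
\E\,\sup_{t\in\R}\bigl|\langle\delta_x,\e^{-\im tH^{\F}}\delta_y\rangle\bigr|
\ \le\ C\,\e^{-|x-y|/\xi}\,,\qquad \xi=\e^{C/F}\,.
\end{equation}
In particular, $H^{\F}$ almost surely has pure point spectrum.
\item{}[Breakdown of the current] For every Fermi energy,
\begin{equation}\label{eq:break}
|\mathbf J|\ \le\ \tau^{-1}\,\e^{C_+/F}\,.
\end{equation}
\item{}[The Kubo formula] Suppose that
$\dist(E_F,\operatorname{spec}H)\ge\Delta>0$ almost surely. If
$\tau\le\e^{c_-/F}$, then for all $t\in[0,\tau]$
\begin{equation}\label{eq:valid}
\bigl|\,\mathbf j(t)-g(t/\tau)\,\sigma\F\,\bigr|\ \le\ C F\,(F+\tau^{-1})\,.
\end{equation}
\end{enumerate}
The constants in (1) and (2) depend only on $\Lat$, $R$, $\|H_0\|$ and $\rho$.
Those in (3) depend also on $\Delta$ and $g$.
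\end{thm}

\noindent{\it Remarks}
\begin{enumerate}
\item Parts (2) and (3) give \eqref{eq:summary}. In a gap they show that
$$\lim_{\tau\to\infty}\limsup_{F\to0}\frac{|\mathbf J-\sigma\F|}{F}=0\,,
\qquad\text{whereas}\qquad \lim_{\tau\to\infty}\mathbf J=0
\quad\text{for each }\F\neq0\,.$$
The matrix $\sigma$ is antisymmetric, and $2\pi\sigma_{12}$ is an integer which
is stable as long as the gap stays open \cite{BES,AG}. It is nonzero, for
example, in both gaps of \eqref{eq:harper} with $B=2\pi/3$ and weak disorder.

\item The length $\xi$ is optimal up to the constant in the exponent. We shall
see that \eqref{eq:loc}, with any $\xi\ge1$, implies $|\mathbf J|\le C\xi^2/\tau$.
If $H$ has a gap with $\sigma\ne0$, comparison with \eqref{eq:valid} at
$\tau=\e^{c_-/F}$ gives $\xi\ge\e^{c/F}$ for small $F$.

\item The proof of (2) uses only that $\varrho(\tau/2)$ is covariant and lies
between $0$ and $1$. So (2) holds at any temperature and for any way of
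switching on the field. It also holds in a mobility gap, where the opposite
order of limits is known to give \eqref{eq:kubo} \cite{BES,AG,BGKS}.

\item Part (3) is of a known type \cite{N91,T,MM}. We include a short proof
because we need it for disordered operators and exponentially long times.

\item The finite bandwidth of $H$ is used in an essential way, and we make no
claim about the continuum model of \cite{ES}. We also do not describe the
crossover $c<F\log\tau<C$ in \eqref{eq:summary}.
\end{enumerate}

Below, $C$ and $c$ denote positive constants which may change from line to line
and never depend on $\F$, $\tau$ or $\omega$. Numbered constants keep their
values. We write $\|H\|$ for a deterministic bound on the norm of $H$.

\section{Localization in the field and the Kubo formula}\label{sec:kubo}

A particle of total energy $E$ is essentially confined to the region
$|\F\cdot x+E|\le\|H\|$. This is a strip of width of order $1/F$, which runs in
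the direction of the Hall current. Each band of $H$ occupies a part of the
strip. Bands with nonzero Chern numbers carry chiral channels, and these
numbers add up to zero, so there are channels running in both directions. The
current can stop only through scattering between them. If the disorder is too
weak to close the gap, such scattering requires tunnelling over a distance of
order $\Delta/F$. We must show that this exponentially weak effect is present
and that it accumulates.

We do not try to compute tunnelling amplitudes. Instead, we consider the
reflection matrix $r$ of a long piece of the strip. Its conditional
expectations, given the potential up to a certain column, form a bounded
martingale. There is therefore a column whose potential has very little
influence on the conditional expectation. The latter is a bounded holomorphic
function of a constant added to the potential on that column. Being nearly
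constant on a real interval, it is nearly constant far out in the complex plane.
But a large imaginary potential acts as a wall, and a wall has a unitary
reflection matrix. Hence $r$ is nearly unitary, and little is transmitted,
although no realization of the potential contains a wall. This leads to the
following estimate.

\begin{prop}[Localization in a strip]\label{prop:strip}
Let $\Lambda$ be a finite set, divided into blocks $B_k$, $k\in\Z$, of at most
$W\ge1$ sites each. Let $A_0$ be a Hermitian matrix on $\ell^2(\Lambda)$ with
$$1_{B_k}A_01_{B_l}=0\quad\text{for }|k-l|\ge2\,,\qquad
\|1_{B_k}A_01_{B_{k+1}}\|\le\kappa\,,$$
and let $V_\omega$ be as in Definition \ref{def:H}. Then for $x\in B_k$ and
$y\in B_l$,
\begin{equation}\label{eq:strip}
\E\,\bigl|(A_0+V_\omega)^{-1}(x,y)\bigr|^{1/3}\ \le\
C\exp\bigl(-|k-l|\,\e^{-C_0W}\bigr)\,,
\end{equation}
where $C$ and $C_0$ depend only on $\kappa$ and $\rho$.
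\end{prop}

\noindent{\it Remark.} The use of a bounded martingale in problems of this kind
goes back to Furstenberg \cite{Fu}. Our use of it was suggested by the
purification of quantum trajectories \cite{MK}. Rare favourable stretches of a
strip appear in \cite{Bo}, and averaging over a scalar parameter attached to a
whole block in \cite{AENSS,Sch}. We have not seen the combination with analytic
continuation before.

\medskip
Nothing is assumed about the diagonal blocks of $A_0$, and this is essential.
The strip occupied by the particle has no sharp edges. Cutting it off at width
$K/F$ causes an error $K^{-cK/F}$, which must be weighed against the length
$\e^{CK/F}$. The error wins for large $K$ because $C_0$ does not depend on the
size of the electric potential. To state the result, let
$G_D(x,y;E)$ be the kernel of $(H^{\F}_D-E)^{-1}$, where $H_D^{\F}$ is the
restriction of $H^{\F}$ to $\ell^2(D)$.

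\begin{prop}[Decay of the Green function in the field]\label{prop:green}
For $0<F\le1$, every finite $D\subset\Lat$, $x,y\in D$ and $E\in\R$,
$$\E\,|G_D(x,y;E)|^{1/3}\ \le\ C\,\e^{-|x-y|/\ell}\,,\qquad \ell=\e^{C/F}\,.$$
\end{prop}

We use two standard facts from the fractional moment method
\cite{AM,A}, \cite[Chapters 7 and 8]{AW}. Let $h$ be the sum of a finite
Hermitian matrix and $V_\omega$, and let $0<s<1$. Then, for $E\in\R$ and any
bounded interval $I$,
\begin{align}
\E\Bigl(|(h-E)^{-1}(x,y)|^s\ \Big|\ \omega_z,\ z\ne x,y\Bigr)\ &\le\ C\,,
\label{eq:apriori}\\
\E\sup_{t}\bigl|\bigl(\e^{-\im th}1_I(h)\bigr)(x,y)\bigr|\ &\le\
C\int_I\E\,|(h-E)^{-1}(x,y)|^s\,\di E\,,\label{eq:corr}
\end{align}
with $C$ depending only on $s$ and $\rho$.

For the last part of the theorem we need an almost stationary state. For
operators, $Q=O(\epsilon)$ will mean that $|Q(x,y)|\le C\epsilon\,\e^{-c|x-y|}$.
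This implies $\|Q\|\le C\epsilon$ and $[x,Q]=O(\epsilon)$, and such bounds can
be multiplied. Put $X=\F\cdot x$.

\begin{prop}[Almost stationary state]\label{prop:neass}
Assume the gap condition of Theorem \ref{thm}(3), and let $0<F\le\Delta/(8R)$.
There are covariant operators $\Pi'=O(F)$ and $\Pi_\gamma$, $0\le\gamma\le1$,
with $\Pi_0=P$, such that $\Pi_\gamma$ is continuously differentiable in
$\gamma$ and
\begin{gather}
[H-\gamma X,\Pi_\gamma]=O(\e^{-c/F})\,,\qquad
\partial_\gamma\Pi_\gamma=\Pi'+O(F^2)\,,\label{eq:neass1}\\
[H,\Pi']=[X,P]\,,\qquad [P,[P,\Pi']]=\Pi'\,.\label{eq:neass2}
\end{gather}
\end{prop}

\begin{proof}[Proof of Theorem \ref{thm}]
Part (1): Let $I$ be the interval of length $2M$ centred at $-\F\cdot y$. Since
$\|(H_D^{\F}+\F\cdot y)\delta_y\|\le\|H\|$, the part of $\delta_y$ with energies
outside $I$ has norm at most $\|H\|/M$. By \eqref{eq:corr} and Proposition
\ref{prop:green},
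$$\E\sup_t\bigl|\langle\delta_x,\e^{-\im tH^{\F}_D}\delta_y\rangle\bigr|
\ \le\ CM\e^{-|x-y|/\ell}+C/M\,.$$
Take $M=\e^{|x-y|/2\ell}$. As $D\uparrow\Lat$, $H^{\F}_D$ converges to $H^{\F}$
in the strong resolvent sense, because finitely supported vectors form a core.
Fatou's lemma gives \eqref{eq:loc}. The RAGE theorem then excludes continuous
spectrum.

Part (2): The field is constant on $[\tau/2,\tau]$. With
$U=\e^{-\im\tau H^{\F}/2}$ we therefore have
$$\int_{\tau/2}^\tau j_k(t)\,\di t=\T\bigl(\varrho(\tau/2)Y_k\bigr)\,,\qquad
Y_k=\int_0^{\tau/2}\e^{\im tH^{\F}}v_k\,\e^{-\im tH^{\F}}\di t=U^*x_kU-x_k\,.$$
Now $\|Y_k\delta_y\|^2=\sum_x|x_k-y_k|^2|U(x,y)|^2$ and $|U(x,y)|\le1$, so
\eqref{eq:loc} gives $\T(Y_k^2)\le C\xi^4$. Since $\T(\varrho^2)\le q$, the
Schwarz inequality yields $|\mathbf J|\le C\xi^2/\tau$. This proves
\eqref{eq:break}.

Part (3): The current is bounded, so we may assume $F\le\Delta/(8R)$. Fix a
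positively oriented contour $\mathcal C$ which encloses the spectrum of $H$
below $E_F$ and stays at distance at least $\Delta$ from the whole spectrum.
With $R_z=(H-z)^{-1}$ we have $P=-\frac1{2\pi\im}\oint_{\mathcal C}R_z\,\di z$,
and $R_z=O(1)$ on $\mathcal C$ by the Combes-Thomas estimate. As in the first
step of Nenciu's expansion \cite{N93}, put
$$Z\ =\ \frac1{2\pi}\oint_{\mathcal C}R_z\,[P,\Pi']\,R_z\,\di z\ =\ O(F)\,.$$
Then $[H,Z]=\im[P,[P,\Pi']]=\im\Pi'$. For
$$\widetilde\varrho(t)\ =\ \Pi_{g(t/\tau)}+\tau^{-1}g'(t/\tau)\,Z$$
it follows from \eqref{eq:neass1} and $[X,Z]=O(F^2)$ that
$$\im\,\partial_t\widetilde\varrho-[H(t),\widetilde\varrho\,]
\ =\ O\bigl(F^2\tau^{-1}+F\tau^{-2}+\e^{-c/F}\bigr)\,.$$
Also $\widetilde\varrho(0)=P+O(F/\tau)$. Duhamel's formula and
$\Pi_\gamma=P+\gamma\Pi'+O(F^2)$ give, for $t\le\tau$,
\begin{equation}\label{eq:state}
\|\varrho(t)-P-g(t/\tau)\Pi'\|\ \le\ C\bigl(F^2+F/\tau+\tau\e^{-c/F}\bigr)\,.
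\end{equation}
For $\tau\le\e^{c/2F}$ the last term is at most $CF^2$.

It remains to compute two traces. The kernel of $[PH,x_j]$ vanishes on the
diagonal. Moreover $\T([P,x_j]H)=0$, since $[P,x_j]$ is off-diagonal with
respect to $P$ and $H$ commutes with $P$. Hence $\T(Pv_j)=0$. Next,
$[v_j,P]=\im[H,[x_j,P]]$ by the Jacobi identity. Using \eqref{eq:neass2} and
cyclicity we find
\begin{align*}
\T(\Pi'v_j)\ &=\ \T\bigl(\Pi'\,[[v_j,P],P]\bigr)
\ =\ \im\,\T\bigl(\Pi'\,[H,[[x_j,P],P]]\bigr)\\
&=\ -\im\,\T\bigl([X,P]\,[[x_j,P],P]\bigr)
\ =\ -\im\,\T\bigl(P\,[[X,P],[x_j,P]]\bigr)\ =\ (\sigma\F)_j\,.
\end{align*}
Together with \eqref{eq:state} this proves \eqref{eq:valid}.
\end{proof}

\section{Conductance and localization in a strip}\label{sec:strip}

This section is devoted to Proposition \ref{prop:strip}. Constants depend only
on $\kappa$ and $\rho$, and $\|\cdot\|_1$, $\|\cdot\|_2$ are the trace and
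Hilbert-Schmidt norms.

We call a matrix $D$ \emph{dissipative} if $D=D_0-\im\Gamma$ with $D_0$
Hermitian and $\Gamma\ge0$. Its inverse $G$ satisfies
\begin{equation}\label{eq:ward}
\Imag G\ =\ G^*\Gamma G\ =\ G\Gamma G^*\,.
\end{equation}
If $\chi$ is the projection onto a set of sites, then on the range of $\chi$
\begin{equation}\label{eq:schur}
\chi(D-\zeta\chi)^{-1}\chi\ =\ (D'-\zeta)^{-1}\,,
\end{equation}
where the Schur complement $D'$ is dissipative and independent of $\zeta$.
Summing over the eigenvalues of $D'$ gives
\begin{equation}\label{eq:wegner}
\int_\R\Imag\Tr\,\chi(D-\zeta\chi)^{-1}\chi\ \di\zeta\ \le\ \pi\rank\chi\,.
\end{equation}
We also need the weak $L^1$ estimate of \cite[Lemma 3.1]{AENSS}. There is an
absolute constant $C$ such that, for every dissipative matrix $D'$, all
matrices $M_1,M_2$ and all $u>0$,
\begin{equation}\label{eq:weak}
\bigl|\{\zeta\in\R:\ \|M_1(D'-\zeta)^{-1}M_2\|_2>u\}\bigr|\ \le\
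C\,\|M_1\|_2\|M_2\|_2\,/\,u\,.
\end{equation}

We shall reduce the proposition to a model in which the only randomness
consists of scalar shifts of the potential on certain blocks.

\begin{defn}
A \emph{chain with $N$ gates} is a random matrix
\begin{equation}\label{eq:chain}
\mathsf H\ =\ A-\sum_{j=1}^N\bigl(\zeta_j^-\chi_j^-+\zeta_j^+\chi_j^+\bigr)
\end{equation}
on $\ell^2(\Lambda_0\sqcup\dots\sqcup\Lambda_N)$ of the following form. The
$\chi_j^-$ and $\chi_j^+$ are projections onto mutually disjoint sets of at most
$W$ sites, contained in $\Lambda_{j-1}$ and $\Lambda_j$ respectively. The matrix
$A$ is deterministic and Hermitian. It couples different $\Lambda_j$ only through
$T_j=\chi_j^-A\chi_j^+$ and $T_j^*$, and $\|T_j\|\le\kappa$. The $\zeta_j^\pm$
are independent and uniformly distributed on $[0,\delta]$.
\end{defn}

We always take $A$ to be generic, in the sense that each of the finitely many
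matrices inverted below, including those in Schur complements, is invertible
for almost all $(\zeta_j^\pm)$. Their determinants are nonzero polynomials in the
diagonal entries of $A$, so only a Lebesgue null set of diagonals is excluded.

The next lemma is the heart of the paper. It bounds the conductance of a chain
between two absorbing contacts.

\begin{lemma}[Decay of the conductance]\label{lm:cond}
Let $\mathsf H$ be a chain with $N\ge2$ gates. Let $\alpha$ and $\beta$ be
projections onto sets of at most $W$ sites in $\Lambda_0$ and $\Lambda_N$. Then
$$\E\,\bigl\|\alpha\,(\mathsf H-\im\alpha-\im\beta)^{-1}\beta\bigr\|_2^2\ \le\
\frac{CW}{\log N}\,.$$
\end{lemma}

\begin{proof}
Let $G=(\mathsf H-\im\alpha-\im\beta)^{-1}$ and
$\eta=2\,\E\|\alpha G\beta\|_2^2$. We may assume $\eta>0$. The reflection matrix
$r=\alpha+2\im\,\alpha G\alpha$ acts on the range of $\alpha$. By \eqref{eq:ward},
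\begin{equation}\label{eq:rr}
\alpha-rr^*\ =\ 4\,\alpha G(\Gamma-\alpha)G^*\alpha\,,
\end{equation}
where $\Gamma=\alpha+\beta$. Thus $\|r\|\le1$ and
$\eta=\frac12\E\Tr(\alpha-r^*r)\le W/2$.

\emph{Step 1: Comparison with a wall.} Fix $j\in\{1,\dots,N\}$. Let $G_j$ be the
inverse of the restriction of $\mathsf H-\im\alpha$ to
$\Lambda_0\cup\dots\cup\Lambda_{j-1}$, and put
$u_j=\alpha+2\im\,\alpha G_j\alpha$. This restriction has $\Gamma=\alpha$, so
$u_j$ is unitary on the range of $\alpha$ by \eqref{eq:rr}. It is measurable with
respect to the $\sigma$-algebra $\mathcal F_j^-$ generated by
$\zeta_1^-,\zeta_1^+,\dots,\zeta_{j-1}^+,\zeta_j^-$.

Let $r_j(\zeta)$ be the matrix $r$ with $\zeta_j^+$ replaced by a number $\zeta$
with $\Imag\zeta\ge0$. It is rational in $\zeta$. Equation \eqref{eq:rr} holds for
it with $\Gamma=\alpha+\beta+(\Imag\zeta)\chi_j^+$, so $\|r_j(\zeta)\|\le1$.
Consequently
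$$f_j(\zeta)\ =\ \E\Tr\bigl(\alpha-u_j^*\,r_j(\zeta)\bigr)$$
is bounded and holomorphic in the upper half plane, continuous up to the real
axis, and satisfies $\Real f_j\ge0$. Its mean over $[0,\delta]$ is
$c_j=\E\Tr(\alpha-u_j^*r)$. The identity
$2\Real\Tr(\alpha-u_j^*r)=\|u_j-r\|_2^2+\Tr(\alpha-r^*r)$ shows that
\begin{equation}\label{eq:cj}
\Real c_j\ \ge\ \eta\,.
\end{equation}

On the other hand, $f_j$ is small far from the real axis. The resolvent identity
gives
$$r_j(\zeta)-u_j\ =\ 2\im\,\alpha G_jT_j\,\bigl(\chi_j^+G\chi_j^+\bigr)\,
T_j^*G_j\alpha\,,$$
with $G$ evaluated at $\zeta_j^+=\zeta$. By \eqref{eq:schur},
$\|\chi_j^+G\chi_j^+\|\le1/\Imag\zeta$. By \eqref{eq:ward},
$$\|\alpha G_j\chi_j^-\|_2^2\ =\ \|\chi_j^-G_j\alpha\|_2^2\ =\
\Imag\Tr\chi_j^-G_j\chi_j^-\,.$$
The average of this quantity over $\zeta_j^-$ is at most $\pi W/\delta$, by
\eqref{eq:wegner}. Therefore
\begin{equation}\label{eq:wall}
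|f_j(\zeta)|\ \le\ \E\|r_j(\zeta)-u_j\|_1\ \le\
\frac{2\pi\kappa^2W}{\delta\,\Imag\zeta}\,.
\end{equation}

\emph{Step 2: A gate of small influence.} Let $\mathcal F_j^+$ be generated by
$\mathcal F_j^-$ and $\zeta_j^+$, and put
$d_j=\E(r|\mathcal F_j^+)-\E(r|\mathcal F_j^-)$. These martingale differences are
orthogonal, so
$$\sum_{j=1}^N\E\|d_j\|_2^2\ \le\ \E\|r\|_2^2\ \le\ W\,.$$
Fix $j$ with $\E\|d_j\|_2^2\le W/N$. Since $u_j$ is $\mathcal F_j^-$-measurable
and $\zeta_j^+$ is independent of $\mathcal F_j^-$, we have
$f_j(\zeta_j^+)-c_j=-\E(\Tr u_j^*d_j\,|\,\zeta_j^+)$. Hence
\begin{equation}\label{eq:flat}
\frac1\delta\int_0^\delta|f_j(\zeta)-c_j|^2\,\di\zeta\ \le\
W\,\E\|d_j\|_2^2\ \le\ \frac{W^2}N\,.
\end{equation}

\emph{Step 3: Analytic continuation.} The function
$$\varphi\ =\ \frac{f_j-c_j}{f_j+\overline{c_j}}$$
is holomorphic in the upper half plane. Since $\Real f_j\ge0$, \eqref{eq:cj}
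gives $|\varphi|\le1$ and $|\varphi|\le|f_j-c_j|/\eta$. By \eqref{eq:flat} and
Jensen's inequality,
$$\frac1\delta\int_0^\delta\log|\varphi(\zeta)|\,\di\zeta\ \le\
\log\frac W{\eta\sqrt N}\,.$$
Put $M=(W/\eta)\max(\delta,4\pi\kappa^2/\delta)$, so that $M\ge\delta$. By
\eqref{eq:wall}, $|f_j(\im M)|\le\eta/2\le|c_j|/2$, and therefore
$|\varphi(\im M)|\ge1/3$. The Poisson kernel of the point $\im M$ is at least
$1/(2\pi M)$ on $[0,\delta]$. As $\log|\varphi|$ is subharmonic and nonpositive,
$$-\log3\ \le\ \frac1{2\pi M}\int_0^\delta\log|\varphi(\zeta)|\,\di\zeta\ \le\
\frac{\delta}{2\pi M}\,\log\frac W{\eta\sqrt N}\,.$$
It follows that $\frac12\log N\le\log(W/\eta)+CW/\eta\le(C+1)W/\eta$, which is
the claim.
\end{proof}

Thus $\e^{CW}$ gates make the conductance smaller than any given constant. To
obtain exponential decay we join such chains in series. The next lemma shows
that a junction costs a factor which does not depend on $W$.

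\begin{lemma}[Joining two chains]\label{lm:join}
Let $\chi^\pm,T,\zeta^\pm$ be the data of one gate, and let
$$\V\ =\ T+T^*+(\im-\zeta^-)\chi^-+(\im-\zeta^+)\chi^+\,.$$
Let $D,M_1,M_2$ be matrices independent of $\zeta^\pm$, with $D+\V$ dissipative.
Then $S=\V-\V(D+\V)^{-1}\V$ satisfies
$$\E\,\|M_1SM_2\|_2^{1/3}\ \le\ C_1\bigl(\|M_1\|_2\|M_2\|_2\bigr)^{1/3}\,.$$
\end{lemma}

\begin{proof}
Use the variables $\zeta=\zeta^+$ and $\zeta^--\zeta^+$, and fix the second one.
With $\chi=\chi^-+\chi^+$ we have $\V=\V_0-\zeta\chi$, where
$\V_0=\chi\V_0\chi$ does not depend on $\zeta$ and $\|\V_0\|\le\kappa+1+\delta$.
By \eqref{eq:schur},
$$M_1SM_2\ =\ M_1\V M_2-M_1(\V_0-\zeta\chi)(D'-\zeta)^{-1}(\V_0-\zeta\chi)M_2\,.$$
The first term has norm at most $C\|M_1\|_2\|M_2\|_2$. Expanding the second gives
four terms, each of which is a factor $1$, $\zeta$ or $\zeta^2$ times an
expression covered by \eqref{eq:weak}. The power $1/3$ of the norm of each has
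integral over $[0,\delta]$ at most $C(\|M_1\|_2\|M_2\|_2)^{1/3}$. Finally, the
joint density of the two variables is bounded by $\delta^{-2}$, and
$|\zeta^--\zeta^+|\le\delta$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:strip}]
By symmetry we may assume $k\le l$.

\emph{Step 1: Producing gates.} For a block $B$, let $\omega'$ be uniform on
$[a_0,a_0+\delta]^B$ and let $\zeta$ be independent and uniform on $[0,\delta]$.
The vector $(\omega'_z-\zeta)_{z\in B}$ has a density which is at most
$\delta^{-|B|}$ and is supported in $[a_0-\delta,a_0+\delta]^B$. So the law of
$(\omega_z)_{z\in B}$ dominates $(\rho_-\delta)^W$ times the law of this vector.
Note that $\rho_-\delta\le1/2$.

Among the blocks strictly between $B_k$ and $B_l$, choose $d\ge(l-k-2)/2$
disjoint pairs of consecutive blocks. We can generate the potential as follows.
Each pair is marked, independently, with probability $p=(\rho_-\delta)^{2W}$. On
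the two blocks of a marked pair the potential is $\omega'-\zeta^-$ and
$\omega'-\zeta^+$ respectively, with independent variables as above. On an
unmarked pair it has the residual law, which is absolutely continuous. On all
other sites, including $x$ and $y$, it is sampled from $\rho$.

Let $n$ be the number of marked pairs. Conditionally on everything except the
variables $\zeta^\pm$, the matrix $A_0+V_\omega$ is a chain $\mathsf H$ with $n$
gates, with $x\in\Lambda_0$ and $y\in\Lambda_n$. Its matrix $A$ is almost surely
generic. We write $\E_\zeta$ for the corresponding conditional expectation.

\emph{Step 2: A product formula.} By Lemma \ref{lm:cond} and Jensen's inequality,
we can choose $N$ with $2\le N\le\e^{CW}$ such that every chain with $N$ gates
obeys
\begin{equation}\label{eq:half}
C_1\,\E\,\bigl\|\alpha(\mathsf H-\im\alpha-\im\beta)^{-1}\beta\bigr\|_2^{1/3}
\ \le\ \tfrac12\,.
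\end{equation}
Suppose $n\ge1$, and let $m=\lfloor(n-1)/(N+1)\rfloor$. The gates with numbers
$1+\nu(N+1)$, $\nu=0,\dots,m$, will be called junctions. Denote their projections
by $\chi^\pm_{(\nu)}$, and the associated operators of Lemma \ref{lm:join} by
$\V_\nu$. In
$$\widehat{\mathsf H}\ =\ \mathsf H-\sum_{\nu=0}^m\V_\nu$$
the coupling across each junction is removed, and its two random shifts are
replaced by the absorbing potential $-\im$. So $\widehat{\mathsf H}$ is a direct
sum over segments $0,\dots,m+1$, with junction $\nu$ lying between segments $\nu$
and $\nu+1$. Segment $0$ contains $x$, and segment $m+1$ contains $y$. Each of
the other segments is a chain with $N$ gates and two absorbing contacts.

Let $\chi^-_{(m+1)}$ be the projection onto $\delta_y$, and define
$$D_\nu=\widehat{\mathsf H}+\sum_{\mu<\nu}\V_\mu\,,\qquad
X_\nu=\langle\delta_x|\,D_\nu^{-1}\chi^-_{(\nu)}\,,\qquad
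\theta_{\nu+1}=\chi^+_{(\nu)}\,\widehat{\mathsf H}^{-1}\chi^-_{(\nu+1)}\,.$$
All $D_\nu$ are dissipative, and $\|X_{m+1}\|_2=|\mathsf H^{-1}(x,y)|$. The
resolvent identity reads
$$D_{\nu+1}^{-1}=D_\nu^{-1}-D_\nu^{-1}S_\nu D_\nu^{-1}\,,\qquad
S_\nu=\V_\nu-\V_\nu D_{\nu+1}^{-1}\V_\nu\,.$$
In $D_\nu$, segment $\nu+1$ is decoupled from all other segments. Hence
$$X_{\nu+1}\ =\ -X_\nu\,S_\nu\,\theta_{\nu+1}\,.$$
Here $X_\nu$ depends only on the gates before junction $\nu$, while
$\theta_{\nu+1}$ depends only on the gates inside segment $\nu+1$. Averaging
first over junction $\nu$ with Lemma \ref{lm:join}, we get
$$\E_\zeta\|X_{\nu+1}\|_2^{1/3}\ \le\
C_1\ \E_\zeta\|X_\nu\|_2^{1/3}\ \E_\zeta\|\theta_{\nu+1}\|_2^{1/3}\,.$$
The bound \eqref{eq:half} applies to $\theta_1,\dots,\theta_m$. Therefore
$$\E_\zeta|\mathsf H^{-1}(x,y)|^{1/3}\ \le\ C_1\,2^{-m}\
\E_\zeta\|X_0\|_2^{1/3}\ \E_\zeta\|\theta_{m+1}\|_2^{1/3}\,.$$

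\emph{Step 3: The remaining averages.} By \eqref{eq:ward},
$\|X_0\|_2^2=\Imag\widehat{\mathsf H}^{-1}(x,x)$ and
$\|\theta_{m+1}\|_2^2=\Imag\widehat{\mathsf H}^{-1}(y,y)$. By \eqref{eq:wegner},
their averages over $\omega_x$ and $\omega_y$, respectively, are at most
$\pi\|\rho\|_\infty$. Given the marks, the two quantities are independent. Thus
$$\E\Bigl(|(A_0+V_\omega)^{-1}(x,y)|^{1/3}\ \Big|\ \text{marks}\Bigr)\ \le\
C\,2^{-n/(N+1)}\,.$$
For $n=0$ this follows from \eqref{eq:apriori}. Finally, $n$ is binomial with
parameters $d$ and $p$, and $1-2^{-u}\ge u/2$ for $0\le u\le1$. So
$$\E\,2^{-n/(N+1)}\ \le\ \exp\Bigl(-\frac{p\,d}{2(N+1)}\Bigr)\,.$$
Since $p/(N+1)\ge\e^{-CW}$, this proves \eqref{eq:strip}.
\end{proof}

\section{Resolvent estimates in the field}\label{sec:field}

Proposition \ref{prop:green} follows from a finite volume criterion of the kind
introduced in \cite{ASFH}, applied to long thin rectangles. We give the argument
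in full, since the dependence of the constants on the field matters.

\begin{proof}[Proof of Proposition \ref{prop:green}]
We suppress $E$ from the notation. Let $\mathbf e=\F/F$, and let
$\mathbf e^\perp$ be a unit vector orthogonal to it. Put $w=K/F\ge K$. The
constant $K\ge\max(32R,16\|H\|,1)$ will be chosen below, and all other constants
are independent of it. For $x\in D$ consider
$$\Lambda\ =\ \bigl\{z\in D:\ |(z-x)\cdot\mathbf e|\le w,\ \
|(z-x)\cdot\mathbf e^\perp|\le L\bigr\}\,.$$
Divide $\Lambda$ into blocks according to the integer part of
$(z-x)\cdot\mathbf e^\perp/R$. Each block has at most $Cw$ sites. Proposition
\ref{prop:strip} applies to the restriction $A_0$ of $H_0-\F\cdot x-E$, with
$\kappa=\|H_0\|$. Write the decay rate that it provides as $\e^{-C_2w}$, with
$C_2\ge1$, and choose
$$L\ =\ \e^{2C_2w}\,.$$
Then $L\ge w$ and $|\Lambda|\le CL^2$. We first estimate $G_\Lambda(x,u)$ for
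sites $u\in\Lambda$ within distance $R$ of the boundary of the rectangle.

\emph{Step 1: The short sides.} If $|(u-x)\cdot\mathbf e^\perp|\ge L-R$, then
\eqref{eq:strip} gives
\begin{equation}\label{eq:short}
\E|G_\Lambda(x,u)|^{1/3}\ \le\ C\exp\bigl(-\e^{C_2w}/R\bigr)\,.
\end{equation}

\emph{Step 2: The long sides.} Suppose $(u-x)\cdot\mathbf e\ge w-R$; the other
sign is treated in the same way. Consider the two slabs of $\Lambda$ in which
$(z-x)\cdot\mathbf e$ lies in $[w/8,w/4]$ and in $[5w/8,3w/4]$. The values of
$\F\cdot z$ on one slab differ from those on the other by at least $3K/8$. So on
one of them, which we call $\Sigma$, we have $|\F\cdot z+E|\ge K/8\ge2\|H\|$. The
Neumann series in $H$ converges on $\Sigma$ and gives
$$|G_\Sigma(a',b')|\ \le\ C\,(8\|H\|/K)^{|a'-b'|/R}\,.$$
The slab separates $\Lambda\setminus\Sigma$ into two parts $\Lambda_-\ni x$ and
$\Lambda_+\ni u$, with no hopping between them. Two applications of the resolvent
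identity give
$$G_\Lambda(x,u)\ =\ \sum G_\Lambda(x,a)\,H_0(a,a')\,G_\Sigma(a',b')\,
H_0(b',b)\,G_{\Sigma\cup\Lambda_+}(b,u)\,,$$
where $a\in\Lambda_-$, $b\in\Lambda_+$ and $a',b'\in\Sigma$. At most $CL^4$ terms
are nonzero, and in each of them $|a'-b'|\ge w/8-2R\ge w/16$. By the Schwarz
inequality and \eqref{eq:apriori} with $s=2/3$,
\begin{equation}\label{eq:long}
\E|G_\Lambda(x,u)|^{1/3}\ \le\ CL^4\,(8\|H\|/K)^{w/(48R)}\,.
\end{equation}

\emph{Step 3: Iteration.} Let $\epsilon$ be the sum of the right hand sides of
\eqref{eq:short} and \eqref{eq:long}. Put
$$\mathcal G(x,y)\ =\ \sup_{D\ni x,y}\E|G_D(x,y)|^{1/3}\,,$$
the supremum being over finite sets. It is bounded by \eqref{eq:apriori}. Let
$\Lambda'$ consist of the sites of $D$ within distance $R$ of the rectangle. If
$|x-y|>3L$, then $y\notin\Lambda'$ and
$$G_D(x,y)\ =\ \sum G_\Lambda(x,u)\,H_0(u,u')\,G_D(u',v)\,H_0(v,v')\,
G_{D\setminus\Lambda'}(v',y)\,,$$
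where $u\in\Lambda$, $u',v\in\Lambda'\setminus\Lambda$ and
$v'\in D\setminus\Lambda'$. Again at most $CL^4$ terms are nonzero, and in each
of them $|v'-x|\le3L$. The first and last Green functions are independent of each
other and of $\omega_{u'},\omega_v$. We average the middle one over these two
variables using \eqref{eq:apriori}, and obtain
$$\mathcal G(x,y)\ \le\ CL^4\epsilon\,\max_{|v'-x|\le3L}\mathcal G(v',y)\,.$$
The prefactor is at most
$$C\exp\Bigl(8C_2w-\frac{\e^{C_2w}}R\Bigr)\ +\
C\exp\Bigl(16C_2w-\frac w{48R}\log\frac K{8\|H\|}\Bigr)\,.$$
Since $w\ge K$ and $C_2$ does not depend on $K$, we can fix $K$ so that this is
at most $1/\e$ for all $0<F\le1$. Iterating, we get
$\mathcal G(x,y)\le C\e^{-|x-y|/3L}$. This is the claim, because
$L=\e^{2C_2K/F}$.
\end{proof}

\noindent{\it Remark.} If \eqref{eq:strip} held with a length $\e^{o(W)}$, the
same proof would give $\xi=\e^{o(1/F)}$. By Remark (2) in Section \ref{sec:main},
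Proposition \ref{prop:strip} is therefore optimal up to the value of $C_0$.

\medskip
To construct the almost stationary state, we truncate the electric potential
around each site so that the gap stays open, and then patch the resulting Fermi
projections together.

\begin{proof}[Proof of Proposition \ref{prop:neass}]
For a real potential $\phi$ with $\|\phi\|_\infty\le\Delta/2$, let
$$R^\phi_z=(H-\phi-z)^{-1}\,,\qquad
P^\phi=-\frac1{2\pi\im}\oint_{\mathcal C}R_z^\phi\,\di z\,.$$
By the Combes-Thomas estimate, $R_z^\phi=O(1)$ uniformly in $\phi$ and
$z\in\mathcal C$. Let $\phi_y(x)$ be the function $\F\cdot(x-y)$ truncated at the
values $\pm\Delta/4$. Define a covariant operator $\Pi_\gamma=O(1)$ by
$$\Pi_\gamma\,\delta_y\ =\ P^{\gamma\phi_y}\,\delta_y\,.$$
Clearly $\Pi_0=P$. The projection $P^{\gamma\phi_y}$ commutes with
$H-\gamma\phi_y$, and $\phi_y(y)=0$. Hence
\begin{align*}
[H-\gamma X,\Pi_\gamma]\,\delta_y\ =\ &\gamma\bigl(\phi_y-\F\cdot(x-y)\bigr)
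P^{\gamma\phi_y}\delta_y\\
&+\sum_{y'}H(y',y)\bigl(P^{\gamma\phi_y}-P^{\gamma\phi_{y'}}\bigr)\delta_{y'}\,.
\end{align*}
The first term vanishes for $|x-y|\le\Delta/(4F)$, so it contributes
$O(\e^{-c/F})$. In the second term $|y'-y|\le R$. There we may replace
$\phi_{y'}$ by $\phi_{y'}+\F\cdot(y'-y)$, since this constant shift moves no
spectrum across $\mathcal C$. The shifted potential coincides with $\phi_y$ for
$|x-y|\le\Delta/(8F)$. By the resolvent identity the second term also contributes
$O(\e^{-c/F})$. This proves the first half of \eqref{eq:neass1}.

Each derivative in $\gamma$ inserts a factor $\phi_y$ between two resolvents, and
$|\phi_y(x)|\le F|x-y|$. Therefore $\partial_\gamma^2\Pi_\gamma=O(F^2)$. At
$\gamma=0$,
$$\partial_\gamma\Pi_\gamma\,\delta_y\ =\
-\frac1{2\pi\im}\oint_{\mathcal C}R_z\,\phi_y\,R_z\,\delta_y\,\di z\,.$$
Replacing $\phi_y$ by $\F\cdot(x-y)$ causes an error $O(F^2)$, because the two
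functions differ by at most $CF^2|x-y|^2$. This gives the second half of
\eqref{eq:neass1}, with
$$\Pi'\ =\ -\frac1{2\pi\im}\oint_{\mathcal C}R_z[X,R_z]\,\di z\ =\
\frac1{2\pi\im}\oint_{\mathcal C}R_z^2\,[X,H]\,R_z\,\di z\ =\ O(F)\,.$$
Since $\oint_{\mathcal C}R_z^2\,\di z=0$, we find
$$[H,\Pi']\ =\ \frac1{2\pi\im}\oint_{\mathcal C}R_z[X,H]R_z\,\di z\ =\ [X,P]\,.$$
The integrand of $(1-P)\Pi'(1-P)$ is holomorphic inside $\mathcal C$. That of
$P\Pi'P$ is holomorphic outside $\mathcal C$ and decays like $|z|^{-3}$. Both
diagonal blocks of $\Pi'$ therefore vanish, which completes the proof of
\eqref{eq:neass2}.
\end{proof}

\end{document}
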